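\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\zset}{\mathbb{Z}}
\newcommand{\Cset}{\mathsf{C}}
\newcommand{\Kset}{\mathsf{K}}
\newcommand{\Fsigma}{\mathcal{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}{\operatorname{av}}

\title{Favourite regions for directed polymers in dimension $1+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The favourite region conjecture asserts that, given its environment, a strongly disordered directed polymer is confined to a window whose size does not grow with its length. We prove it in dimension $1+1$, at every inverse temperature $\beta>0$ and for every non-degenerate i.i.d.\ environment, with no moment assumption. To our knowledge it was known only for exactly solvable models. We give an almost sure statement for the endpoint, and a bound in expectation which is uniform in the length of the polymer and in the time at which it is observed. For the simple random walk, under moment conditions, we also show that different starting points lead to the same region, and that the favourite corridor has width $O(\beta^{-2})$ at high temperature.
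\end{abstract}

\section{Introduction and notations}

A directed polymer is a random path whose law is tilted by a random potential. Let $\Gamma_n$ be the set of paths $s=(s_0,\dots,s_n)\in\zset^{n+1}$ such that $s_0=0$ and $|s_i-s_{i-1}|\le1$ for all $i$. A \emph{site} is a pair $z=(i,x)$ of integers with $i\ge1$, and we write $z\in s$ when $s_i=x$. The \emph{environment} is a family $\{\omega_z\}$ of real random variables indexed by the sites, with law $\PP$ and expectation $\PE$. Given $\beta>0$ and a probability $\Pi_n$ on $\Gamma_n$, the \emph{polymer measure} is
\begin{equation}\label{eq:polymer}
\mu_n(s)=\frac{\Pi_n(s)}{Z_n}\exp\Big(\beta\sum_{i=1}^n\omega_{(i,s_i)}\Big),
\end{equation}
where $Z_n$ is the normalizing constant. In the standard model $\Pi_n$ is the law of the simple random walk. Other choices give polymers with a fixed endpoint, a drift or a wall. We denote by $S$ a path with law $\mu_n$, by $(S,S')$ a pair with law $\mu_n^{\otimes2}$, and by $\nu[f]$ the integral of $f$ under a measure $\nu$. The $\sigma$-field generated by $\{\omega_{(i,x)}: i\le t\}$ is denoted by $\Fsigma_t$; it is trivial for $t\le0$.

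Without the potential, the endpoint of the simple random walk is spread over about $\sqrt n$ sites. The \emph{favourite region conjecture} states that, in strong disorder, a bounded number of neighbouring sites carries almost all of the mass, that is,
\begin{equation}\label{eq:conjecture}
\lim_{r\to\infty}\ \sup_{n\ge1}\ \PE\Big[\min_{x\in\zset}\mu_n(|S_n-x|>r)\Big]=0 .
\end{equation}
The same is expected at intermediate times, so that the path should follow a corridor of bounded width. See \cite{comets} for the background and \cite{bc,dz} for discussions of the conjecture. We recall the results with which ours should be compared.

The first localization theorems \cite{ch,csy} state that, when the quenched and annealed free energies differ,
\[
\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\max_x\mu_n(S_n=x)>0,\qquad\PP\text{-a.s.}
\]
In dimension $1+1$ the two free energies differ for all $\beta>0$ \cite{cv,lacoin}. These theorems produce an atom of positive mass, but do not locate the rest of the mass.

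The closest general result is due to Bates and Chatterjee \cite{bc}. Under exponential moment conditions, and in any dimension when the free energies differ, they proved that for every $\delta>0$ there exist $r<\infty$ and $\theta>0$ such that
\begin{equation}\label{eq:density}
\liminf_{N\to\infty}\frac1N\,\#\Big\{n\le N:\ \max_x\mu_n(|S_n-x|\le r)>1-\delta\Big\}\ge\theta,\qquad\PP\text{-a.s.}
\end{equation}
This was extended to other reference walks in \cite{bates18} and to continuous space in \cite{bs,bm}. The method allows the mass to be split, at most times, between clusters that are far apart. To take $\theta$ close to $1$, \cite{bc} requires a ``single copy condition'', which is left open there.

For the whole path, positive overlap with one favourite path is known at large $\beta$ for certain models \cite{cc,chatterjee}. Positive overlap with one of boundedly many paths is known for Gaussian environments \cite{bcgauss,bates21}. At a fixed temperature, these results do not confine the polymer to a single corridor for almost all of its length.

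The conjecture itself has been established in exactly solvable cases: by Comets and Nguyen \cite{cn} for the log-gamma polymer with stationary boundaries, and by Das and Zhu \cite{dz} for the continuum polymer; see also \cite{dgl}. These proofs rely on a random walk or Brownian description of the free energy profile, which is not available for a general environment.

A related argument appears in nonlinear filtering. Gassiat, Landelle and Moulines \cite{glm}, building on \cite{dfmp,kv}, study the filter of a non-ergodic signal, which is a normalized measure of the same type as \eqref{eq:polymer}. They write the difference of two filters as an antisymmetric expectation over two copies of the signal, and they introduce local Doeblin sets which move with the data. Part of the expectation cancels whenever both copies are in these sets. Excursions outside the sets are controlled by assuming that the likelihood is small there.

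The potential of a polymer is stationary in space, so this last assumption has no counterpart. Our proof also has a two-copy cancellation, which works in the opposite direction. We attach moving sets to one of the copies, and we compare two environments which differ at a single site. What survives the cancellation is the probability that one copy visits this site while the sets of the other copy miss it. Summing over the sites, the time spent outside the moving sets is bounded in terms of their area and their entropy. Both can be kept small, because a Lipschitz path is nearly straight at most scales.

In this way we prove that, for every non-degenerate i.i.d.\ environment, there is a path $\sigma^n\in\Gamma_n$, depending on the environment, such that
\[
\PE\,\mu_n\big(|S_t-\sigma^n_t|>r\big)\le c\,\frac{(\log\log r)^{1/2}}{(\log r)^{1/4}},\qquad 1\le t\le n,\quad r\ge3,
\]
where $c$ depends only on $\beta$ and on the law of the environment (Theorem \ref{thm:expectation}). This gives \eqref{eq:conjecture}, at the endpoint and at all intermediate times. Theorem \ref{thm:pathwise} gives \eqref{eq:density} with $\theta$ arbitrarily close to $1$. The conjecture in higher dimensions is not addressed.

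Section \ref{sec:results} contains the main theorems and derives them from three propositions. Section \ref{sec:srw} gives two further results for the simple random walk. The propositions are proved in Sections \ref{sec:proofs-main}, \ref{sec:proof-forget} and \ref{sec:proof-width}.

\section{Main results}\label{sec:results}

The following set-valued functions resemble the local Doeblin set functions of \cite{glm}. Their argument is a path instead of an observation.

\begin{defn}[Covering function]
Let $U$ be a set of sites. A \emph{covering function} on $U$ is a non-random map $\Cset$ from $\Gamma_n$ to the finite subsets of $U$ such that, for all $s\in\Gamma_n$, every site of $U$ visited by $s$ belongs to $\Cset(s)$.
\end{defn}

The laws $\Pi_n$ are arbitrary throughout this section, and we make a single assumption.
\begin{enumerate}
\item[(H1)] The variables $\omega_z$ are i.i.d.\ and not almost surely constant.
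\end{enumerate}
Under (H1) we can fix $a<b$ and $p_0>0$ such that $\PP(\omega_z\le a)\ge p_0$ and $\PP(\omega_z\ge b)\ge p_0$. Let $\varphi$ be the continuous function which equals $0$ on $(-\infty,a]$, equals $1$ on $[b,\infty)$ and is affine on $[a,b]$. Set
\begin{equation}\label{eq:kappa}
\xi_z=\varphi(\omega_z)-\PE\varphi(\omega_z),\qquad \kappa=\frac{p_0}{4}\big(1-e^{-\beta(b-a)/2}\big).
\end{equation}
Let $\bar\mu_n=\PE\mu_n$ be the averaged law of the path. We write $\Ent_\nu(X)$ and $\Ent_\nu(X\mid Y)$ for the Shannon entropy and conditional entropy of functions of $S$ when $S$ has law $\nu$. All logarithms are natural.

The next two propositions bound the same quantity from below and from above. They are proved, together with Proposition \ref{prop:tubes}, in Section \ref{sec:proofs-main}.

\begin{prop}\label{prop:lower}
Assume (H1), and let $\Cset$ be a covering function on $U$. Then
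\[
\kappa\sum_{z\in U}\PE\,\mu_n^{\otimes2}\big(z\in S,\ z\notin\Cset(S')\big)\le\PE\,\mu_n\Big[\sum_{z\in\Cset(S)}\xi_z\Big].
\]
\end{prop}

\begin{prop}\label{prop:upper}
Assume (H1), and let $\Cset$ be a covering function on $U$. Then
\[
\PE\,\mu_n\Big[\sum_{z\in\Cset(S)}\xi_z\Big]\le\Big(\frac12\,\bar\mu_n\big[|\Cset(S)|\big]\,\Ent_{\bar\mu_n}\big(\Cset(S)\big)\Big)^{1/2}.
\]
\end{prop}

Both proofs use only that the variables in $U$ have the law given by (H1) and are independent of the others. The two propositions therefore remain true when the variables outside $U$ are frozen at arbitrary values, with $\PE$ and $\bar\mu_n$ referring to the average over the variables in $U$. Comparing a response to the disorder with its fluctuations is in the spirit of \cite{aw,np}, and sums of the environment over coarse-grained corridors appear in \cite{lacoin}. Proposition \ref{prop:upper} is a standard bound on selection bias; see \cite{rz}.

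We now need covering functions of small area and small entropy. Fix a time window $[t-k,t]\subset[0,n]$. If $2^j$ divides $k$, cut the window into consecutive blocks $[u,u+2^j]$, called blocks of \emph{level} $j$, and let $\av_j$ denote the average over these blocks. Define
\begin{equation}\label{eq:V}
V_j(s)=\av_j\Big(2^{-j}\max_{u\le i\le u+2^j}|s_i-s_u|\Big)^2\le1 .
\end{equation}

\begin{prop}\label{prop:tubes}
Let $q\ge2$ and $j_0\ge0$ be integers, and let $k$ be a positive multiple of $2^{j_0}4^{q^2}$ with $k\le t\le n$. Let $\nu$ be a probability on $\Gamma_n$, and let $v\ge2^{-j_0}$ satisfy $\nu[V_{j_0}]\le v^2$. Then there exist an integer $1\le\ell\le2^{j_0}4^{q^2}$ and a covering function $\Cset$ on $\{t-k+1,\dots,t\}\times\zset$ such that
\[
\nu\big[|\Cset(S)|\big]\le\frac{21\,v\,k\,\ell}{q},\qquad \Ent_\nu\big(\Cset(S)\mid S_t\big)\le\frac{11\,k\log q}{\ell}.
\]
Moreover, each section $\{x:(i,x)\in\Cset(s)\}$ is an interval of $\zset$.
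\end{prop}

The scale $\ell$ disappears from the product of these two bounds, and for large $q$ the product is much smaller than $k^2$. Combining the three propositions gives an explicit bound on one range of distances. For $q\ge2$ and $1\le t\le n$, set
\[
k_q=8^{q^2},\qquad r_q=k_q^2,\qquad \delta_q=\frac{14}{\kappa}\Big(\frac{\log q}{q}\Big)^{1/2},\qquad
Y^q_{t,n}=\mu_n^{\otimes2}\big(r_q<|S_t-S'_t|\le r_{2q}\big).
\]

\begin{thm}\label{thm:range}
Assume (H1). For all $q\ge2$ and $1\le t\le n$,
\[
\PE\big[Y^q_{t,n}\,\big|\,\Fsigma_{t-k_q}\big]\le256\,\delta_q,\qquad\PP\text{-a.s.}
\]
\end{thm}

\begin{proof}
Write $k=k_q$ and $R=r_{2q}=2^{24q^2}$. If $t<k$, then $|S_t-S'_t|\le2t<r_q$ and $Y^q_{t,n}=0$. We therefore assume $t\ge k$. For $D\subset\zset$, set
\[
F(D)=\mu_n(S_t\in D),\qquad D^+=\{x\in\zset:\operatorname{dist}(x,D)\le2k\}.
\]

\emph{Step 1: a given set is unlikely to share the mass with distant points.}
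Let $D$ be non-empty with $|D^+|\le4R$, and let
\[
U=\{(i,x):\ t-k<i\le t,\ \operatorname{dist}(x,D)\le k\}.
\]
A path with $s_t\in D$ visits $k$ sites of $U$, and a path with $s_t\notin D^+$ visits none. Freeze the variables outside $U$, and denote by $\PE_U$ the average over those in $U$. We claim that
\begin{equation}\label{eq:step1}
\PE_U\big[F(D)\,(1-F(D^+))\big]\le\delta_q .
\end{equation}

Apply Proposition \ref{prop:tubes} with $\nu=\PE_U\mu_n$, $j_0=0$ and $v=1$. It gives $\ell\le2^{-q^2}k$ and a covering function $\Cset$, neither of which depends on the variables in $U$. Put $\Cset'(s)=\Cset(s)\cap U$ if $s_t\in D^+$, and $\Cset'(s)=\emptyset$ otherwise. Then $\Cset'$ is a covering function on $U$, and
\[
\sum_{z\in U}\mu_n^{\otimes2}\big(z\in S,\ z\notin\Cset'(S')\big)\ge k\,F(D)\,(1-F(D^+)).
\]
Let $\zeta$ be equal to $S_t$ if $S_t\in D^+$, and to an extra symbol otherwise. Since $\Cset'(S)$ is empty in the second case,
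\[
\Ent_\nu(\Cset'(S))\le\Ent_\nu(\zeta)+\Ent_\nu(\Cset'(S)\mid\zeta)\le\log(4R+1)+\Ent_\nu(\Cset(S)\mid S_t).
\]
Propositions \ref{prop:lower} and \ref{prop:upper}, after division by $k$, now yield
\[
\kappa\,\PE_U\big[F(D)(1-F(D^+))\big]\le\Big(\frac{21}{2q}\big\{2^{-q^2}\log(4R+1)+11\log q\big\}\Big)^{1/2}.
\]
For $q\ge2$ we have $2^{-q^2}\log(4R+1)\le2^{-q^2}(24q^2+3)\log2\le7\log q$. Since $21\cdot18/2\le14^2$, this proves \eqref{eq:step1}.

\emph{Step 2: a bound which can be summed over space.}
Let $D'\subset\zset\setminus D^+$ and $\rho=F(D')/(1-F(D^+))$, with $0/0=0$. This ratio involves only paths that avoid $U$, so it does not depend on the variables in $U$. Moreover, $\rho\le1$ and
\[
\rho=\rho\,(1-F(D^+))+\rho\,F(D^+)\le F(D'\cup D^+).
\]
By \eqref{eq:step1}, $\PE_U[F(D)F(D')]\le\delta_q\,\rho$. As $\Fsigma_{t-k}$ is generated by variables outside $U$, we obtain
\begin{equation}\label{eq:step2}
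\PE\big[F(D)F(D')\,\big|\,\Fsigma_{t-k}\big]\le\delta_q\,\PE\big[F(D'\cup D^+)\,\big|\,\Fsigma_{t-k}\big].
\end{equation}
This also holds, trivially, when $D$ is empty.

\emph{Step 3: separating the two copies.}
Partition $\zset$ into cells of $k$ consecutive integers. Keep each cell with probability $1/2$, independently of the other cells and of the environment. Let $A$ be the union of the kept cells, and let $\mathrm E_A$ be the average over $A$. For $y\in\zset$, set
\[
I_y=\{y,\dots,y+2R-1\},\qquad D_y=A\cap I_y,\qquad D'_y=I_y\setminus D_y^+ .
\]
Suppose that $k^2<|x-x'|\le R$. At least $R$ of the intervals $I_y$ contain both $x$ and $x'$. The interval $[x'-2k,x'+2k]$ meets five cells, and none of them contains $x$ because $k^2\ge3k$. With probability $2^{-6}$ these five cells are discarded and the cell of $x$ is kept. In that case $x\in D_y$ and $x'\in D'_y$ for each of the above values of $y$. Hence
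\[
Y^q_{t,n}\le\frac{64}{R}\,\mathrm E_A\sum_{y\in\zset}F(D_y)F(D'_y).
\]
Now $D'_y\cup D_y^+\subset I_y^+$, and $\sum_yF(I_y^+)=|I_0^+|=2R+4k\le4R$. Applying \eqref{eq:step2} for each $A$ and each $y$ gives the result.
\end{proof}

It remains to add up the ranges of distances. Define the \emph{median path} $\sigma^n$ and the rate $\varepsilon$ by
\[
\sigma^n_t=\min\{x:\ \mu_n(S_t\le x)\ge1/2\},\qquad \varepsilon(r)=\frac{(\log\log r)^{1/2}}{(\log r)^{1/4}},\quad r\ge3 .
\]
Since $|S_t-S_{t-1}|\le1$, we have $\sigma^n\in\Gamma_n$. For $r\ge r_2$, let $q$ be the largest integer such that $r_q\le r$, and let $Q(r)=\{q,2q,4q,\dots\}$. Each of the events $\{S'_t\le\sigma^n_t\}$ and $\{S'_t\ge\sigma^n_t\}$ has probability at least $1/2$, so that
\begin{equation}\label{eq:ranges}
\mu_n\big(|S_t-\sigma^n_t|>r\big)\le2\,\mu_n^{\otimes2}\big(|S_t-S'_t|>r\big)\le2\sum_{q'\in Q(r)}Y^{q'}_{t,n}.
\end{equation}
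The integer $q$ is within constant factors of $(\log r)^{1/2}$. Hence there is a universal constant $C$ such that
\begin{equation}\label{eq:sum}
512\sum_{q'\in Q(r)}\delta_{q'}\le\frac{C}{\kappa}\,\varepsilon(r),\qquad r\ge r_2 .
\end{equation}
We enlarge $C$ so that $C\varepsilon(r)\ge1$ on $[3,r_2]$. As $\kappa\le1$, the next two theorems then need a proof only for $r\ge r_2$. The first is an almost sure statement.

\begin{thm}\label{thm:pathwise}
Assume (H1). For every $\beta>0$, every sequence $\{\Pi_n\}$ and every $r\ge3$,
\[
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\mu_n\big(|S_n-\sigma^n_n|>r\big)\le\frac C\kappa\,\varepsilon(r),\qquad\PP\text{-a.s.}
\]
In particular, for all $\delta>0$ and $\theta<1$, there exists $r$ such that \eqref{eq:density} holds.
\end{thm}

\begin{proof}
The variable $Y^q_{n,n}$ is $\Fsigma_n$-measurable and takes values in $[0,1]$. Set
\[
M^q_N=\sum_{n=1}^N\big(Y^q_{n,n}-\PE[Y^q_{n,n}\mid\Fsigma_{n-k_q}]\big).
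\]
Along each residue class modulo $k_q$, the summands are martingale differences. H\"older's inequality over the $k_q$ classes and Hoeffding's lemma give $\PE\exp(\tau M^q_N)\le\exp(\tau^2k_qN/8)$ for all $\tau>0$. If $r_q<2N$, that is $k_q<\sqrt{2N}$, it follows that
\[
\PP\big(M^q_N\ge N^{7/8}\big)\le\exp\big(-2N^{3/4}/k_q\big)\le\exp\big(-N^{1/4}\big).
\]
There are at most $\log(2N)$ such values of $q$. For the other values, $Y^q_{n,n}=0$ for all $n\le N$. By the Borel--Cantelli lemma and Theorem \ref{thm:range}, almost surely, for all large $N$,
\[
\frac1N\sum_{n=1}^N\sum_{q\in Q(r)}Y^q_{n,n}\le256\sum_{q\in Q(r)}\delta_q+N^{-1/8}\log(2N).
\]
The first assertion follows from \eqref{eq:ranges} and \eqref{eq:sum}. By Markov's inequality, \eqref{eq:density} then holds with $\theta=1-C\varepsilon(r)/(\kappa\delta)$.
\end{proof}

The second statement involves no averaging in $n$, and contains \eqref{eq:conjecture}.

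\begin{thm}\label{thm:expectation}
Assume (H1). For every $\beta>0$, all $1\le t\le n$, every probability $\Pi_n$ on $\Gamma_n$ and every $r\ge3$,
\[
\PE\,\mu_n\big(|S_t-\sigma^n_t|>r\big)\le\frac C\kappa\,\varepsilon(r).
\]
\end{thm}

\begin{proof}
Take expectations in \eqref{eq:ranges}, then use Theorem \ref{thm:range} and \eqref{eq:sum}.
\end{proof}

Averaging over $t$ shows that the expected fraction of time spent outside the corridor of half-width $r$ around the single path $\sigma^n$ is at most $C\varepsilon(r)/\kappa$, whatever the length $n$.

The region may also be centred at a mode of the law of $S_t$, as in \cite{cn,dz}. Indeed, if $\mu_n(|S_t-\sigma^n_t|\le r)\ge1/2$, a mode has mass at least $1/(4r+2)$. If in addition $\mu_n(|S_t-\sigma^n_t|>r')<1/(4r+2)$, every mode lies within $r'$ of $\sigma^n_t$. By Theorem \ref{thm:expectation}, both conditions hold with probability close to one, uniformly in $t$ and $n$, when $r$ and then $r'$ are chosen large.

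The rate $\varepsilon(r)$ is presumably far from optimal for the simple random walk. By analogy with the continuum polymer \cite{dgl}, one expects a tail of order $r^{-1/2}$.

\section{The simple random walk polymer}\label{sec:srw}

In this section $\Pi_n$ is the law of the simple symmetric random walk. We write $\omega$ for a generic variable of the environment and set $\lambda(\beta)=\log\PE e^{\beta\omega}$.

\subsection{Polymers with different starting points}

Let $\mu_n^x$ be the polymer measure, in the same environment, for the walk started at $x$. Bakhtin and Dow \cite{bd} proved a joint version of localization with positive density for polymers with different starting points. To obtain a joint version of Theorem \ref{thm:expectation}, we show that the starting point is forgotten. Here local Doeblin sets depending on the environment serve the same purpose as in \cite{glm}. We assume:
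\begin{enumerate}
\item[(E1)] $\PE|\omega|<\infty$ and $\lambda(\beta)<\infty$.
\end{enumerate}
Write $S_{t:n}=(S_t,\dots,S_n)$ and $\|\nu-\nu'\|_{\mathrm{TV}}=\sup_B|\nu(B)-\nu'(B)|$.

\begin{prop}\label{prop:forget}
Assume (H1) and (E1). There is a constant $C'$, depending only on $\beta$ and on the law of $\omega$, such that for all $2\le t\le n$ and all integers $L\ge1$,
\[
\PE\max_{|x|\le L}\big\|\mu_n^{2x}(S_{t:n}\in\cdot)-\mu_n^0(S_{t:n}\in\cdot)\big\|_{\mathrm{TV}}\le C'L\,(\log t)^{-1/4}.
\]
Consequently, for all $r\ge3$,
\[
\PE\max_{|x|\le L}\mu_n^{2x}\big(|S_t-\sigma^n_t|>r\big)\le\frac C\kappa\,\varepsilon(r)+C'L\,(\log t)^{-1/4}.
\]
\end{prop}

For large $t$ all these polymers thus have the same favourite region, and its size does not depend on $L$. The first bound is a finite-volume relative of the coalescence theorems of \cite{ln,jra}.

\subsection{Width of the corridor at high temperature}

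For small $\beta$, the disorder begins to act at times of order $\beta^{-4}$ and at distances of order $\beta^{-2}$ \cite{akq}. The next result shows that the corridor is not wider than this, however long the polymer is. We assume:
\begin{enumerate}
\item[(E2)] $\PE e^{\tau|\omega|}<\infty$ for all $\tau>0$.
\end{enumerate}
We use the following theorem of Alexander and Y{\i}ld{\i}r{\i}m \cite{ay}, proved earlier for Gaussian environments in \cite{lacoin}. Under (H1) and (E2), there exist $c_1<\infty$ and $\beta_0\in(0,1]$ such that
\begin{equation}\label{eq:gap}
\lambda(\beta)-\lim_{n\to\infty}n^{-1}\PE\log Z_n\le c_1\beta^4,\qquad0<\beta\le\beta_0 .
\end{equation}

\begin{prop}\label{prop:width}
Assume (H1) and (E2). There is a constant $C''$, depending only on the law of $\omega$, such that for all $0<\beta\le\beta_0$ and $r\ge3$,
\[
\limsup_{n\to\infty}\frac1n\sum_{t=1}^n\PE\,\mu_n\big(|S_t-\sigma^n_t|>r\beta^{-2}\big)\le C''\varepsilon(r).
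\]
\end{prop}

\section{Proofs of Propositions \ref{prop:lower}, \ref{prop:upper} and \ref{prop:tubes}}\label{sec:proofs-main}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix $z\in U$ and freeze all the variables other than $\omega_z$. Put $\chi(s)=\1\{z\in s\}$ and $f(s)=\1\{z\in\Cset(s)\}$. Since $\Cset$ is a covering function, $\chi\le f$. When $\omega_z=w$, the polymer measure has the form
\[
\mu^{(w)}(s)=m(s)\,e^{\beta w\chi(s)}/Z^{(w)},
\]
where $m$ does not depend on $w$. For $w>w'$, we write the difference of the two normalized measures on the product space:
\[
\mu^{(w)}[f]-\mu^{(w')}[f]=\frac{1}{Z^{(w)}Z^{(w')}}\sum_{s,s'}m(s)m(s')\,e^{\beta w\chi(s)+\beta w'\chi(s')}\{f(s)-f(s')\}.
\]
The terms with $\chi(s)=\chi(s')$ cancel when $s$ and $s'$ are exchanged. We group each remaining pair with its exchange. Since $\chi(s)=1$ implies $f(s)=1$, and $f(s')=0$ implies $\chi(s')=0$, we get
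\begin{align}
\mu^{(w)}[f]-\mu^{(w')}[f]&=\frac{e^{\beta w}-e^{\beta w'}}{Z^{(w)}Z^{(w')}}\sum_{\chi(s)=1,\ \chi(s')=0}m(s)m(s')\{1-f(s')\}\notag\\
&=\big(1-e^{-\beta(w-w')}\big)\,\mu^{(w)}[\chi]\;\mu^{(w')}[1-f].\label{eq:cancel}
\end{align}
Let $G(w)=\mu^{(w)}[\chi]\,\mu^{(w)}[1-f]$. The first factor is non-decreasing in $w$, and the second is non-increasing by \eqref{eq:cancel}. Hence $\mu^{(w)}[\chi]\,\mu^{(w')}[1-f]\ge\max\{G(w),G(w')\}$ for $w>w'$.

Let $\eta$ and $\eta'$ be independent copies of $\omega_z$. As $\varphi$ is non-decreasing,
\begin{align*}
\operatorname{Cov}\big(\varphi(\eta),\mu^{(\eta)}[f]\big)&=\tfrac12\,\PE\Big[\{\varphi(\eta)-\varphi(\eta')\}\{\mu^{(\eta)}[f]-\mu^{(\eta')}[f]\}\Big]\\
&\ge\tfrac12\,\PE\Big[G(\eta)\,|\varphi(\eta)-\varphi(\eta')|\,\big(1-e^{-\beta|\eta-\eta'|}\big)\Big].
\end{align*}
Given $\eta$, restrict the last expectation to $\{\eta'\le a\}$ if $\eta\ge(a+b)/2$, and to $\{\eta'\ge b\}$ otherwise. This event has conditional probability at least $p_0$. On it, $|\varphi(\eta)-\varphi(\eta')|\ge1/2$ and $|\eta-\eta'|\ge(b-a)/2$. The covariance is therefore at least $\kappa\,\PE G(\eta)$. Integrating the frozen variables gives
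\[
\PE\big[\xi_z\,\mu_n(z\in\Cset(S))\big]\ge\kappa\,\PE\,\mu_n^{\otimes2}\big(z\in S,\ z\notin\Cset(S')\big).
\]
We conclude by summing over $z\in U$. Only finitely many terms are non-zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\pi(T)=\bar\mu_n(\Cset(S)=T)$. For $\tau>0$ and each set $T$ with $\pi(T)>0$, put
\[
X_T=\tau\sum_{z\in T}\xi_z-\frac{\tau^2}{8}|T|+\log\pi(T).
\]
The $\xi_z$ are independent and centred, and they take values in an interval of length one. By Hoeffding's lemma, $\PE\sum_Te^{X_T}\le1$. Jensen's inequality then gives
\[
\PE\,\mu_n[X_{\Cset(S)}]\le\PE\log\sum_Te^{X_T}\le0 .
\]
In other words,
\[
\PE\,\mu_n\Big[\sum_{z\in\Cset(S)}\xi_z\Big]\le\frac\tau8\,\bar\mu_n\big[|\Cset(S)|\big]+\frac1\tau\Ent_{\bar\mu_n}(\Cset(S)).
\]
Taking the infimum over $\tau$ completes the proof.
\end{proof}

The next proof starts with the dyadic form of a square function estimate of Dorronsoro \cite{dorronsoro} and Jones \cite{jones}, which we derive for completeness. A similar balance between area and deviation from straightness occurs in \cite{ls,dw}.

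\begin{proof}[Proof of Proposition \ref{prop:tubes}]
\emph{Choice of the scale.} Fix a path $s$, and let $j_1=j_0+2q^2$. For $j_0\le j\le j_1$, let $s^{(j)}$ be the function which agrees with $s$ at the endpoints of the blocks of level $j$ and is affine on each of them. For a block $B$ of level $j$, let $g_B$ be the slope of $s^{(j)}$ on $B$, and let $d_B=\max_{i\in B}|s_i-s^{(j)}_i|$. Set
\[
E_j=\av_j\,g_B^2,\qquad\theta_j=\big\{\av_j(2^{-j}d_B)^2\big\}^{1/2}.
\]
If $B$ has level $j>j_0$, let $e_B$ be the value of $|s-s^{(j)}|$ at its midpoint, which is also the maximum of $|s^{(j-1)}-s^{(j)}|$ on $B$. If $B$ has level $j_0$, let $e_B=d_B$. Put $\alpha_j=\{\av_j(2^{-j}e_B)^2\}^{1/2}$.

By \eqref{eq:V}, $\alpha_{j_0}^2\le4V_{j_0}$ and $E_{j_0}\le V_{j_0}$. For $j>j_0$, the two halves of a block $B$ of level $j$ have slopes $g_B\pm2^{1-j}e_B$. Thus $E_{j-1}-E_j=4\alpha_j^2$, and
\begin{equation}\label{eq:energy}
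E_j\le V_{j_0},\qquad\sum_{j=j_0}^{j_1}\alpha_j^2\le\frac{17}{4}V_{j_0}.
\end{equation}
For a block $B$ of level $j$, telescoping the interpolations gives
\[
d_B\le\sum_{i=j_0}^j\max\{e_{B'}:\ B'\subset B\text{ of level }i\}.
\]
We bound each maximum by the root of the sum of the $2^{j-i}$ squares, and apply Minkowski's inequality. This gives $\theta_j\le\sum_{i=j_0}^j2^{-(j-i)/2}\alpha_i$. By Young's inequality and \eqref{eq:energy},
\[
\sum_{j=j_0}^{j_1}\theta_j^2\le(1-2^{-1/2})^{-2}\,\frac{17}{4}\,V_{j_0}\le50\,V_{j_0}.
\]
Now integrate with respect to $\nu$. Among the $q^2$ levels $j_0+q^2<j\le j_1$, at least one satisfies $\nu[\theta_j^2]\le50v^2/q^2$, and hence $\nu[\theta_j]\le8v/q$. We fix such a level $j$ and set
\[
\ell=2^j,\qquad h=v\ell/q .
\]
Since $v\ge2^{-j_0}$, we have $h\ge2^{q^2}/q\ge1$.

\emph{Construction of the sets.} For a path $s$ and a block $B=[u,u+\ell]$ of level $j$, define the integers
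\[
N_B=\lfloor s_{u+\ell}/h\rfloor-\lfloor s_u/h\rfloor,\qquad W_B=\lceil d_B/h\rceil+1 .
\]
Let $\hat s$ be the function which equals $h\lfloor s_u/h\rfloor$ at each endpoint $u$ of a block of level $j$ and is affine on each such block. Let $\Cset(s)$ be the union over these blocks of the sets
\[
\{(i,x):\ u<i\le u+\ell,\ |x-\hat s_i|\le hW_B\}.
\]
On $B$ we have $|s_i-\hat s_i|\le d_B+h\le hW_B$. Hence $\Cset$ is a covering function, and its sections are intervals.

\emph{Area and entropy.} We have $|N_B|\le\ell|g_B|/h+1$ and $W_B\le d_B/h+2$. By the Cauchy--Schwarz inequality, \eqref{eq:energy} and the choice of $j$,
\begin{equation}\label{eq:means}
\nu\big[\av_j|N_B|\big]\le q+1,\qquad\nu\big[\av_jW_B\big]\le10 .
\end{equation}
Since $|\Cset(s)|\le k\av_j(2hW_B+1)$ and $h\ge1$, we get $\nu[|\Cset(S)|]\le21kh$. This is the first bound.

The set $\Cset(s)$ is determined by $s_t$ and the $k/\ell$ pairs $(N_B,W_B)$. For an integer-valued variable $X$ and $c>0$, comparison with the law proportional to $e^{-|x|/c}$ gives
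\[
\Ent_\nu(X)\le\nu[|X|]/c+\log(2c+1).
\]
We take $c=q+1$ for $N_B$ and $c=10$ for $W_B$. By subadditivity of the entropy and \eqref{eq:means},
\[
\Ent_\nu(\Cset(S)\mid S_t)\le\frac k\ell\big\{2+\log(2q+3)+\log21\big\}\le\frac{11\,k\log q}{\ell},
\]
where the last inequality holds for all $q\ge2$.
\end{proof}

\section{Proof of Proposition \ref{prop:forget}}\label{sec:proof-forget}

Fix $n$. Let $Z_{i,n}(x)$ be the normalizing constant of the polymer which starts from $x$ at time $i$ and collects the potential at times $i+1,\dots,n$. Under each measure $\mu_n^y$, the path is a Markov chain which jumps from $x$ at time $i$ to $x\pm1$ with probability
\[
p_i^\pm(x)=\frac{e^{\beta\omega_{(i+1,x\pm1)}}\,Z_{i+1,n}(x\pm1)}{2\,Z_{i,n}(x)}.
\]
These probabilities do not depend on $y$. The variable $Z_{i,n}(x)$ has the law of $Z_{n-i}$, and its logarithm is integrable by (E1). Since $\PE[Z_j\mid\Fsigma_{j-1}]=e^{\lambda(\beta)}Z_{j-1}$, Jensen's inequality gives $\PE\log Z_j-\PE\log Z_{j-1}\le\lambda(\beta)$. Therefore
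\begin{equation}\label{eq:elliptic}
\PE\big[-\log p_i^\pm(x)\big]\le c_0,\qquad c_0=\log2+\lambda(\beta)-\beta\,\PE\omega .
\end{equation}

For an integer $m\ge1$ and $0\le i\le n-m$, define the environment-dependent set
\[
\Kset_i=\big\{x:\ p_j^\pm(y)\ge e^{-m^3}\text{ for all }i\le j<i+m\text{ and }x\le y\le x+2m\big\}.
\]
By \eqref{eq:elliptic} and Markov's inequality, $\PP(x\notin\Kset_i)\le2m(2m+1)c_0/m^3\le6c_0/m$.

Given the environment, draw at each $(i,x)$ with $0\le i<n$ an independent arrow, equal to $\pm1$ with probability $p_i^\pm(x)$. From now on $\PP$ and $\PE$ include the arrows. For even $x$, let $X^x$ be the path which follows the arrows from $(0,x)$. Given the environment, it has law $\mu_n^x$. Two such paths stay together once they meet, and by parity they cannot cross without meeting. The joint law of the environment and the arrows is invariant under spatial shifts. Thus the gap $G_i=X_i^2-X_i^0$ is even and non-negative, and $\PE G_i=2$. In particular $\PP(G_i>2m)\le1/m$.

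Let $y_0\in\{0,1\}$ have the parity of $i$. Decomposing according to the value of $X_i^0$ and shifting this value to $y_0$, we obtain
\[
\PP\big(G_i>0,\ X_i^0\notin\Kset_i\big)=\sum_{x\in2\zset}\PP\big(X_i^x=y_0<X_i^{x+2},\ y_0\notin\Kset_i\big)\le\PP(y_0\notin\Kset_i)\le\frac{6c_0}{m},
\]
because the events in the sum are disjoint.

Put $u_i=\PP(G_i>0)$ and $\gamma=(1+6c_0)/m$. The event $\{0<G_i\le2m,\ X_i^0\in\Kset_i\}$ has probability at least $u_i-\gamma$. On this event the two paths meet by time $i+m$ if each takes $G_i/2$ steps towards the other. Given the environment and the arrows before time $i$, this has probability at least $e^{-2m^4}$. Hence
\[
u_{i+m}-\gamma\le\big(1-e^{-2m^4}\big)(u_i-\gamma).
\]
As $u_i$ is non-increasing, it follows that
\[
u_t\le\frac{1+6c_0}{m}+\big(1-e^{-2m^4}\big)^{\lfloor t/m\rfloor}.
\]
For $t\ge e^4$, choose $m=\lfloor(\frac14\log t)^{1/4}\rfloor$, so that $e^{-2m^4}\ge t^{-1/2}$. For smaller $t$, use $u_t\le1$. We obtain $u_t\le\frac12C'(\log t)^{-1/4}$ for all $2\le t\le n$, with $C'$ depending only on $c_0$.

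The maximum of the total variation distances is at most the conditional probability, given the environment, that $X_t^{2x}\ne X_t^{2x+2}$ for some $-L\le x<L$. Its expectation is at most $2Lu_t$. This proves the first bound, and the second follows from Theorem \ref{thm:expectation}. \qed

\section{Proof of Proposition \ref{prop:width}}\label{sec:proof-width}

The constants $c_2,c_3,\dots$ below depend only on the law of $\omega$. By enlarging $C''$ we may assume $r\ge16^4$. Let $q\ge2$ be the largest integer such that $16^{q^2}\le r$, and choose $j_0$ such that $\beta^{-4}\le2^{j_0}<2\beta^{-4}$. For large $n$, let $k$ be the largest multiple of $2^{j_0}4^{q^2}$ not exceeding $n$. We work in the window $[0,k]$. Note that $k/n\to1$.

We first bound $\bar\mu_n[V_{j_0}]$. For a block $B=[u,u+2^{j_0}]$, let $O_B=\max_{i\in B}|S_i-S_u|$. Then
\[
kV_{j_0}/4=\sum_BO_B^2/2^{j_0+2}.
\]
Under $\Pi_n$ the variables $O_B$ are independent, and $\Pi_n(O_B\ge x)\le2\exp(-x^2/2^{j_0+1})$ by the maximal form of Hoeffding's inequality. Hence
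\[
\Pi_n\big[\exp(O_B^2/2^{j_0+2})\big]\le1+\int_1^\infty2y^{-2}\,dy=3 .
\]
Applying Jensen's inequality twice,
\begin{align*}
\frac k4\,\bar\mu_n[V_{j_0}]\le\PE\log\mu_n\big[e^{kV_{j_0}/4}\big]
&\le\log\PE\Big(Z_n\,\mu_n\big[e^{kV_{j_0}/4}\big]\Big)-\PE\log Z_n\\
&\le k2^{-j_0}\log3+n\lambda(\beta)-\PE\log Z_n .
\end{align*}
By \eqref{eq:gap}, for all large $n$ we have $\bar\mu_n[V_{j_0}]\le v^2$, where $v=c_2\beta^2$ and $c_2=(5+4c_1)^{1/2}$. Also $v\ge\beta^4\ge2^{-j_0}$.

Let $\ell$ and $\Cset$ be given by Proposition \ref{prop:tubes} with $t=k$ and $\nu=\bar\mu_n$. Since $\Ent_\nu(S_k)\le\log(2k+1)$, Propositions \ref{prop:lower} and \ref{prop:upper} give
\[
\frac1k\sum_{i=1}^k\PE\,\mu_n^{\otimes2}\big((i,S_i)\notin\Cset(S')\big)\le\frac1\kappa\Big(\frac{21v}{2q}\Big\{\frac{\ell\log(2k+1)}{k}+11\log q\Big\}\Big)^{1/2}.
\]
The scale $\ell$ stays bounded as $n\to\infty$, and $\kappa\ge c_3\beta$ for $\beta\le1$ by \eqref{eq:kappa}. The upper limit of the right-hand side is therefore at most $c_4(q^{-1}\log q)^{1/2}\le c_5\,\varepsilon(r)$.

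Suppose now that $(i,S_i)\in\Cset(S')$ and $|S_i-S'_i|>r\beta^{-2}$. The section of $\Cset(S')$ at time $i$ is an interval containing $S_i$ and $S'_i$, so it has more than $r\beta^{-2}$ points. The expected fraction of such times $i\le k$ is at most
\[
\frac{\bar\mu_n[|\Cset(S)|]}{k\,r\beta^{-2}}\le\frac{21\,v\,\ell\,\beta^2}{q\,r}\le\frac{21\,c_2\,4^{q^2}}{r}\le\frac{21\,c_2}{\sqrt r}.
\]
Adding the two contributions, we obtain
\[
\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\PE\,\mu_n^{\otimes2}\big(|S_i-S'_i|>r\beta^{-2}\big)\le c_6\,\varepsilon(r).
\]
The first inequality in \eqref{eq:ranges} completes the proof. \qed

\end{document}
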